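\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\def\A{\mathcal A}
\def\B{\mathcal B}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\J{\mathcal J}
\def\M{\mathcal M}
\def\N{\mathcal N}
\def\O{\mathcal O}
\def\Z{\mathcal Z}
\def\FF{\mathbb F}
\def\PP{\mathbb P}
\def\VV{\mathbb V}
\def\Sym{\operatorname{Sym}}
\def\Spec{\operatorname{Spec}}

\title[Unipotent torsors and unirationality of $M_{g,n}$]
{Pointed curves in small characteristic: \\ unipotent torsors \\ and unirationality of $M_{g,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space $M_{g,n}$ is unirational for every $n$ when $2\le g\le 5$ in characteristic $2$, and when $g=2,3$ in characteristic $3$. For $g\ge 3$ and large $n$, these spaces are at the same time of general type. The proof deforms a curve, together with any number of its points, along a torsor under a connected unipotent group. In the opposite direction, we show that in every characteristic $p\ge 7$ the space $M_{2,n}$ is not uniruled for large $n$.
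\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and $M_{g,n}$ the coarse moduli space over $k$ of smooth curves of genus $g$ with $n$ ordered marked points. A variety is {\em unirational} if it is dominated by a projective space, and {\em uniruled} if it is dominated by a product $Y\times\PP^1$ of the same dimension. The dominant rational maps here may be inseparable. We call a pluricanonical form {\em regular} if it has no divisorial pole on any normal birational model. A variety $X$ is {\em of general type} if the ring of regular forms has transcendence degree $\dim X+1$. For smooth projective $X$ this is the usual definition.

Over the complex numbers, each $M_{g,n}$ with $g\ge2$ is of general type for large $n$, and so is not uniruled. For instance, $M_{3,n}$, $M_{4,n}$, $M_{5,n}$ are rational for $n\le 14$, $15$, $12$ respectively \cite{CF}, and of general type for $n\ge 15$, $16$, $15$ \cite{dP,L}. In characteristic $p$, general type does not rule out unirationality \cite{Sh}. Using Frobenius eigenvalues instead, W.~Sawin \cite{Sa} proved that $M_{1,n}$ is not uniruled for $n\ge p\ge 11$. He asked whether, for some $p$, infinitely many of the spaces $M_{1,n}$, or of the spaces $M_g$, are uniruled. We answer the corresponding question for the spaces $M_{g,n}$ with $g\ge 2$: infinitely many of them can be unirational, even while being of general type.

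\medskip

{\tt Theorem.} {\em (i) The space $M_{g,n}$ is unirational for all $n\ge0$ if
\[ p=2,\ \ g=2,3,4,5, \qquad\text{or}\qquad p=3,\ \ g=2,3. \]
For $p=2$, the hyperelliptic locus in $M_{g,n}$ is unirational for all $g\ge2$ and all $n$.

(ii) For $p\ge7$, the space $M_{2,n}$ is not uniruled once $n\ge n_p$, where $n_7=n_{13}=16$, and $n_p=2p-4$ otherwise.

(iii) For every $p$ and $g\ge3$, the space $M_{g,n}$ is of general type for all sufficiently large $n$.}

\medskip

{\tt Remark.} In genus $2$, the theorem decides whether infinitely many $M_{2,n}$ are uniruled for every prime except $p=5$. We do not settle that case, nor the pairs $(g,p)$ with $g\ge3$ outside the list (i). Sawin's question about $M_g$ for large $g$ is not answered here.

\section*{Marked points as a torsor}

Let us call an extension of $k$ {\em unirational} if it lies in the perfect closure of some $k(t_1,\dots,t_N)$. This property survives adjoining a variable and passing to the perfect closure. A variety is unirational exactly when its function field is, because the fields $k(t_1^{1/p^e},\dots,t_N^{1/p^e})$ are purely transcendental.

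Over a perfect field, a smooth connected unipotent group is an iterated extension of additive groups, and each of its torsors is isomorphic to an affine space. Therefore:

\smallskip

\noindent $(*)$ {\em If $T$ is a torsor under a smooth connected unipotent group over a perfect unirational field, then the closure of the image of any rational map from $T$ to a $k$-variety is unirational.}

\smallskip

We first apply this to hyperelliptic curves. For $p=2$, the generic hyperelliptic curve $C$ of genus $g$ has the equation $y^2+h(x)y=f(x)$, where $h$ and $f$ have degrees $g+1$ and $2g+2$, and independent coefficients. Let $K$ be the field generated over $k$ by these coefficients. Over the perfect closure of $K(x_1,\dots,x_n)$, consider
\[ T=\{(s,y_1,\dots,y_n) : \ y_i^2+h(x_i)y_i=f(x_i)+s,\ \ i=1,\dots,n\}. \]
A general point of $T$ is a hyperelliptic curve $y^2+hy=f+s$ with the marked points $(x_i,y_i)$. At $s=0$ we get the generic point of the hyperelliptic locus in $M_{g,n}$.

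Dropping the terms $f(x_i)$, we obtain a smooth unipotent group under which $T$ is a torsor. In the coordinates $z_i=y_i/h(x_i)$, its equations are
\[ z_i^2+z_i=s/h(x_i)^2. \]
The elements $h(x_i)^{-2}$ are linearly independent over $\FF_2$, and a nonzero multiple of $s$ cannot be written as $z^2+z$ with $z$ rational in $s$. By Artin--Schreier theory, the group is connected. Thus $(*)$ proves the hyperelliptic statement, and with it the case $p=g=2$.

Artin--Schreier base changes were used by R.~Pries and D.~Ulmer \cite{PU} to produce Jacobians of large rank over rational function fields. Special non-isotrivial curves with arbitrarily many points over $\FF_p(t)$ were found in \cite{CUV}. For our purpose the family has to pass through the general curve, and for $g\ge3$ that curve is not an Artin--Schreier cover. We will use instead the classical isomorphisms $S_3=AGL_1(\FF_3)$ and $S_4=AGL_2(\FF_2)$, which turn covers of degree $3$ and $4$ into torsors under twisted forms of $\FF_3$ and $\FF_2^2$.

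\section*{Covers of degree 3 and 4}

In this section $(p,r)$ is $(3,1)$ or $(2,2)$, and $d=p^r=pr=r+2$.

\medskip

{\tt Theorem} (unipotent deformations). {\em Let $C$ be a smooth projective geometrically connected curve of genus $g\ge2$ over a unirational field $K$, and $\pi:C\to\PP^1$ a map of degree $d$. Suppose that over $\bar K$:

(a) $\pi$ is separable, is not Galois, and is not a composition of two maps of smaller degree;

(b) some fiber of $\pi$ has the form $pD$ for a divisor $D$.

Then for every $n$ the image of $C^n$ in $M_{g,n}$ is contained in a unirational subvariety.}

\medskip

We may assume that $K$ is perfect. The proof has four steps.

\smallskip

{\em Additive equations.} We use the theorem of Casnati and Ekedahl \cite[Theorem 2.1]{CE}, valid in all characteristics (see also \cite{LVW}). It embeds $C$ into $\PP(\E)=\operatorname{Proj}\Sym\E$ as the zero scheme of a system of equations
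\[ Q:\F\to\Sym^p\E, \]
where $\E$ and $\F$ are bundles on $\PP^1$ of ranks $r+1$ and $r$. Every fiber of $\pi$ is a complete intersection: a cubic in $\PP^1$, or the intersection of two conics in $\PP^2$. An embedding with such fibers is unique, that is, an isomorphism of covers extends to the ambient projective bundles. (Up to a twist, adjunction identifies $\E$ with the kernel of the trace $\pi_*\omega_{C/\PP^1}\to\O$.)

Let $\E^{(p)}\subset\Sym^p\E$ be the subbundle spanned by $p$-th powers, and
\[ \bar Q:\F\to\Sym^p\E/\E^{(p)} \]
the induced map. It fails to be injective at a point of $\PP^1(\bar K)$ exactly when one of the equations of the fiber is the $p$-th power of a linear form $l$. This is equivalent to the fiber being of the form $pD$. Indeed, if $l^p$ is one of the equations of a complete intersection, then all its multiplicities are divisible by $p$. Conversely, $D$ has degree $r$, so it lies on a hyperplane $l=0$ in $\PP^r$, and then $l^p$ vanishes on $pD$. Hence $\bar Q$ is generically injective by (a), and drops rank somewhere by (b).

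For a line subbundle $\Z\subset\E$, the image of $\Z^{p-1}\E$ in $\Sym^p\E/\E^{(p)}$ is a subbundle of rank $r$, isomorphic to $\Z^{p-1}\otimes\E/\Z$. Over a field, every subspace of dimension $r$ arises in this way. For $p=3$, the line spanned by $aX+bY$ yields the line spanned by $aX^2Y-bXY^2$. For $p=2$, the quotient is $\bigwedge^2E$ with $\dim E=3$, and every plane in it has the form $Z\wedge E$. Applying this at the generic point of $\PP^1$ and saturating, we find $\Z$ such that
\[ Q(\F)\subset\E^{(p)}+\Z^{p-1}\E. \]

Twist $\E$ by $\Z^{-1}$ and $\F$ by $\Z^{-p}$, so that $\Z=\O$, with a generator $Z$. In local coordinates $Z,Y_1,\dots,Y_r$, each equation of $C$ now reads
\[ \sum_j a_jY_j^p+Z^{p-1}\sum_j b_jY_j=eZ^p. \]
The complement of $Z=0$ in $\PP(\E)$ is a torsor under $\A=(\E/\O)^*$. The coefficients $a_j,b_j$ do not change under translations. So the left-hand sides, taken at $Z=1$, define a homomorphism of group schemes over $\PP^1$,
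\[ \phi:\A\to\B,\qquad \B=\F^*. \]
Its linear part is the transpose of $\bar Q$, whose determinant is nonzero and has a zero. Therefore $\deg\B>\deg\A$, and by Riemann--Roch,
\begin{equation}\label{chi}
\chi(\B)>\chi(\A).
\end{equation}

Let $x$ be the coordinate on $\PP^1$. The generic fiber of $\pi$ is irreducible and does not lie in a hyperplane, so it misses $Z=0$. It is thus a torsor under the kernel $V\cong\FF_p^r$ of $\phi$ at the generic point, where $\phi$ is an \'etale isogeny. {\em The Galois group of $\bar K(x)$ acts on $V$ irreducibly and nontrivially.} Indeed, the quotient by a proper nonzero invariant subgroup would factor $\pi$, and a trivial action would make $\pi$ Galois.

\smallskip

{\em The group of deformations.} Let $U_0,U_1$ be the standard charts of $\PP^1$. Consider triples
\[ s=(\xi,e_0,e_1)\in\A(U_0\cap U_1)\times\B(U_0)\times\B(U_1),\qquad \phi(\xi)=e_0-e_1. \]
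They form a group, since $\phi$ is additive. Given a triple, glue $\A|_{U_0}$ and $\A|_{U_1}$ by $y_0=y_1+\xi$, and complete the resulting affine bundle to a projective one. The equations $\phi(y_0)=e_0$ and $\phi(y_1)=e_1$, homogenized to degree $p$, agree on the overlap and cut out a subscheme. Splitting $\O\subset\E$ over the two charts, we see that $C$ is obtained in this way from some triple $s_*$.

Fix a finite-dimensional subspace $\Xi\subset\A(U_0\cap U_1)$ mapping isomorphically onto $H^1(\A)$. The triples with $\xi\in\Xi$ form a closed subgroup of a finite-dimensional vector group. It is an extension of the kernel of the homomorphism $\Xi\to H^1(\B)$, induced by $\phi$, by $H^0(\B)$. Let $H$ be its reduced identity component. As $K$ is perfect, $H$ is a smooth connected unipotent group, and by (\ref{chi}),
\begin{equation}\label{dim}
\dim H\ \ge\ h^0(\B)+h^1(\A)-h^1(\B)\ >\ h^0(\A).
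\end{equation}
For $s\in H$, let $C_s$ be the subscheme defined by the triple $s_*+s$. These subschemes form a proper family, locally cut out by $r$ equations, with $C_0=C$. So for $s$ in an open neighborhood of $0$, the curve $C_s$ is smooth of genus $g$ and finite over $\PP^1$.

\smallskip

{\em The deformation is not trivial.} We claim that for general $s\in H(\bar K)$, there is no rational section $y$ of $\A$ over $\bar K$ with $\phi(y)=e_0(s)$.

Suppose there is one. Translation by $y$ identifies the generic fibers of $C$ and $C_s$ over $\PP^1$, and so defines an isomorphism of these smooth covers. It extends to an isomorphism of the ambient projective bundles. On the geometric generic fiber $\PP^r$, the extension agrees with the translation at $r+2$ points in general position, and hence everywhere.

A translation is given by a unipotent matrix. If such a matrix is proportional to an invertible matrix over a discrete valuation ring, then comparing determinants shows that its own entries lie in that ring. Thus $y$ is regular on $U_0$. In the other chart the translation is by $y-\xi$, which is therefore regular on $U_1$. It follows that $\xi\in\Xi$ is a coboundary, so that $\xi=0$, $y\in H^0(\A)$, and $s=(0,\phi(y),\phi(y))$. By (\ref{dim}), such $s$ are not dense in $H$. This proves the claim.

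\smallskip

{\em Adding the marked points.} Over $K(x_1,\dots,x_n)$, put
\begin{align*}
T&=\{(s,y_1,\dots,y_n):\ s\in H,\ \ \phi(y_i)=e_0(s_*+s)(x_i)\},\\
G&=\{(s,y_1,\dots,y_n):\ s\in H,\ \ \phi(y_i)=e_0(s)(x_i)\},
\end{align*}
where $y_i$ lies in the fiber of $\A$ at $x_i$. Then $G$ is a smooth unipotent group, and $T$ is a $G$-torsor. The projection $G\to H$ is finite \'etale, with kernel $V_1\oplus\dots\oplus V_n$, where $V_i$ is the copy of $V$ at $x_i$. The identity component $G^0$ maps onto $H$. So $G$ is connected if and only if
\[ N=G^0\cap(V_1\oplus\dots\oplus V_n) \]
is the whole kernel. The subgroup $N$ is invariant under the Galois group of $\bar K(x_1,\dots,x_n)$. Since the $x_i$ are independent, this group acts through the full product $\Gamma_1\times\dots\times\Gamma_n$ of the monodromy groups of the $V_i$.

Let first $n=1$. By irreducibility, $N$ is $0$ or $V$. If $N=0$, then $G^0\to H$ is an isomorphism over $\bar K(x)$. Its inverse assigns to every $s\in H(\bar K)$ a rational section $y$ with $\phi(y)=e_0(s)$, which we have just excluded. Hence $G$ is connected for $n=1$.

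For arbitrary $n$, it follows that $G^0$ maps onto the group of pairs $(s,y_i)$ for each $i$, and so $N$ projects onto each $V_i$. Choose $v\in N$ and $\gamma\in\Gamma_i$ which moves the component $v_i$. Then $\gamma v-v$ is a nonzero element of $N\cap V_i$. By irreducibility, $V_i\subset N$. Thus $G$ is connected.

Finally, sending a point of $T$ to the curve $C_s$ with the marked points $(x_i,y_i)$, we obtain a rational map from $T$ to $M_{g,n}$. It is defined along the fiber $s=0$, which lies over the generic point of $C^n$. The theorem now follows from $(*)$, applied over the perfect closure of $K(x_1,\dots,x_n)$.

\section*{Pencils on a general curve}

To finish the proof of part (i), we need a cover satisfying (a) and (b), defined over a unirational field, whose source has generic moduli. The remaining cases are $p=3$, $g=2,3$, and $p=2$, $g=3,4,5$. Let $C$ be the generic curve of genus $g$, taken for now over an algebraically closed field $\Omega$. It has no nontrivial automorphisms if $g\ge3$, and only the hyperelliptic involution if $g=2$ (see \cite{Po}).

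Condition (a) holds for {\em every} map $C\to\PP^1$ of degree $d$. Such a map is not Galois, for lack of automorphisms. If $d=3$, it is separable because $g>0$. If $d=4$ and it factors through a map $C\to C'$ of degree $2$, then either $C$ has an involution, or $C'$ is the Frobenius twist of $C$ and $C$ is hyperelliptic. Both are impossible. An inseparable map of degree $4$ would factor through Frobenius, and so is excluded too.

For (b), it suffices to find an effective divisor $D$ of degree $r$ such that $|pD|$ has no base points, and then to choose a base-point-free pencil containing $pD$. Let $p=3$. For $g=2$, take for $D$ any non-Weierstrass point. For $g=3$, the evaluations $H^0(\omega_C)\to\omega_C|_{3P}$ form a map of rank $3$ bundles on $C$. Its determinant is a section of $\omega_C^{\otimes6}$, and so vanishes at some $P$. Then $h^0(3P)=2$ and $h^0(2P)=1$, and we take $D=P$.

Let $p=2$, and consider
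\[ \Sigma=\{(P_1,P_2)\in C\times C:\ h^0(2P_1+2P_2)\ge2\}. \]
This is the locus where $H^0(\omega_C)$ fails to generate the rank $4$ bundle $\J$ with the fibers $\omega_C|_{2P_1+2P_2}$. As a degeneracy locus, it has dimension at least $5-g$ if it is nonempty. Let $\kappa_1,\kappa_2$ be the canonical classes of the factors, $\Delta$ the diagonal, and $m=2g-2$. The Chern roots of $\J$ are $\kappa_1$, $2\kappa_1$, $\kappa_2-2\Delta$, $2\kappa_2-2\Delta$. From $\kappa_1\kappa_2=m^2$, $\kappa_i\Delta=m$, and $\Delta^2=-m$, we find
\[ c_1(\J)^2=18m^2-64m,\qquad c_2(\J)=9m^2-22m. \]
For $g=3$, $\Sigma$ is the whole surface. If it were empty for $g=4$, then $\J$ would be trivial, whereas $c_1^2=264$. If it were empty for $g=5$, then $\J$ would be the quotient of a trivial bundle by a line bundle, forcing $c_1^2=c_2$, whereas $c_1^2-c_2=240$. Thus $\dim\Sigma\ge5-g$.

If $(P_1,P_2)\in\Sigma$ and $|2P_1+2P_2|$ has a base point, then $2P_1+P_2$ or $P_1+2P_2$ belongs to a $g^1_3$. Every $g^1_3$ on $C$ is base-point-free and separable, and so has finitely many non-reduced members. The $g^1_3$'s form a one-parameter family for $g=3$, there are at most two for $g=4$, and there are none for $g=5$, where $C$ is an intersection of three quadrics. So the pairs with a base point form a set of dimension at most $4-g$, empty for $g=5$. Any other point of $\Sigma$ gives the required $D$.

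It remains to replace $\Omega$ with a unirational field. Put the fiber $pD$ over $\infty$, and let $Q:\F\to\Sym^p\E$ be the equations of the cover. The bundles $\E,\F$ are sums of line bundles, and so are defined over $k$. Some line $\lambda\subset\F_\infty\otimes\Omega$ is sent by $Q$ into $\E^{(p)}_\infty\otimes\Omega$. As $r\le2$, its field of definition $k(\lambda)$ is $k$ or a rational function field in one variable. All maps $\F\to\Sym^p\E$ which send $\lambda$ into $p$-th powers form a linear space $W$ over $k(\lambda)$, whose function field $K$ is purely transcendental over $k$.

The generic point of $W$ specializes to $Q$. Hence it defines a smooth cover of degree $d$ and genus $g$ over $K$, whose source is again the generic point of $M_g$. This cover satisfies (a) by the argument above, and (b) by the definition of $W$. The theorem on unipotent deformations now gives a unirational subvariety containing the generic point of $M_{g,n}$. This proves part (i).

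\section*{Genus two in characteristic $p\ge7$}

Part (ii) follows by Sawin's method, with Siegel modular forms in place of elliptic ones. We may assume $k=\overline{\FF}_p$. For a variety of dimension $m$ over $\FF_p$, the eigenvalues of Frobenius on compactly supported $\ell$-adic cohomology are algebraic integers dividing $p^m$. If the variety is geometrically uniruled, then the eigenvalues on $H^m_c$ divide $p^{m-1}$. See \cite[Section 1]{Sa} for both facts.

Let $\VV$ be the standard local system of rank $4$ and weight $1$ on the stack $\A_2$ of principally polarized abelian surfaces. For $a\ge b\ge0$ with $n=a+b$ even and positive, let $\VV_{a,b}$ be the summand of highest weight $(a,b)$ in $\VV^{\otimes n}$. By Petersen's theorem \cite[Theorem 2.1]{Pe}, the semisimplification of $H^3_c(\A_2,\VV_{a,b})$ contains the weight $n+3$ part of the Galois representation \cite{W} of each level one Siegel cusp eigenform of type $\Sym^{a-b}\otimes\det^{b+3}$. This cohomology is unchanged by reduction modulo $p$ (see \cite[Chapter VI]{FC}). We claim that:

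\smallskip

\noindent{\em If an eigenvalue $\alpha$ of Frobenius on $H^3_c(\A_2,\VV_{a,b})$ does not divide $p^{n+2}$, then $M_{2,n'}$ is not uniruled for $n'\ge n$.}

\smallskip

Indeed, the complement of $\M_2$ in $\A_2$ is the symmetric square of $\A_1$. Its cohomology with coefficients in $\VV_{a,b}$ is made of subquotients of the cohomology of products of two fiber powers of the universal elliptic curve, of total dimension $n+2$. Its eigenvalues therefore divide $p^{n+2}$. By excision, $\alpha$ occurs in $H^3_c(\M_2,\VV_{a,b})$. By the K\"unneth formula and the degeneration of the Leray spectral sequence, this is a summand in $H^{n+3}_c$ of the $n$-th fiber power of the universal curve. The coarse space of that fiber power has dimension $n+3$ and is birational to $M_{2,n}$, which is thus not uniruled. The same follows for $n'>n$ by induction, since the general fiber of a map forgetting one point is a curve of genus $2$.

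Let $p=11$ or $p\ge17$. Then $X_0(p)$ has positive genus, so there is a newform of weight $2$ and level $p$, and it has $a_p=\pm1$. By Serre's theorem \cite[Section 3.3]{Se}, its reduction at a prime over $p$ is the reduction of a level one cusp form of weight $p+1$. Multiplying by $E_{p-1}\equiv1$ raises the weight to $2p$. Since $T_p\equiv U_p$ modulo $p$, there is a level one cusp eigenform $f$ of weight $2p$ with $a_p(f)$ a unit at some prime over $p$.

The Saito--Kurokawa lift of $f$ has weight $p+1$, and the pure part of its Galois representation is the representation of $f$ (see \cite[Section 2]{Pe}). Here $a=b=p-2$ and $n=2p-4$. The two eigenvalues of Frobenius have sum $a_p(f)$ and product $p^{n+3}$. One of them is a unit at the chosen prime, and so the other does not divide $p^{n+2}$.

For $p=7,13$, take the cusp form of type $\Sym^6\otimes\det^8$, so that $(a,b)=(11,5)$ and $n=16$. Its Hecke eigenvalues are (see \cite[Section 6]{FG} and \cite[Appendix C]{CL})
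\[ \lambda(7)=-107822000\equiv1 \bmod 7,\qquad \lambda(13)=9952079500\equiv-1 \bmod 13. \]
The four eigenvalues of Frobenius have sum $\lambda(p)$, and are permuted by $\alpha\mapsto p^{19}/\alpha$. Again one of them is a unit at a prime over $p$, and its partner does not divide $p^{18}$. This proves part (ii).

\section*{General type in arbitrary genus}

In characteristic zero, part (iii) is a case of the fibered power theorem of Caporaso, Harris and Mazur \cite{CHM}. We follow their strategy, using the different to control ramification, which here may be wild.

Let $g\ge3$, $K=k(M_g)$, and $F=k(M_{g,n})$. There is a finite cover $B\to\overline M_g$, with $B$ normal and $K'=k(B)$ Galois over $K$, which carries a universal stable curve $f:X\to B$ (see \cite[2.24]{dJ}). Its relative dualizing sheaf $\omega$ is big \cite{K}. The function field of the fiber power $X^n$ is $F'=F\otimes_KK'$. For a divisorial valuation $v$ of $F$, let $\eta_v$ be a generator of the canonical sheaf at $v$. Call an $m$-canonical form $\eta$ on $F'$ {\em good} if $v'(\eta/\eta_v^m)\ge0$ for all $v$ and all extensions $v'$ of $v$ to $F'$.

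Cover $\overline M_g$ by finitely many affine charts $\Spec A$, with preimages $\Spec A'\subset B$. In each $A'$ choose a separating transcendence basis $t_1,\dots,t_{3g-3}$, a nonzero element $a$ vanishing where the fibers of $f$ are singular, and a generator $\theta$ of $K'/K$, with minimal polynomial $h$ over $A$. Put
\[ \beta_A=a\,h'(\theta)\,dt_1\wedge\dots\wedge dt_{3g-3}. \]
Let $\N$ be an invertible sheaf of rational top forms on $B$ which is contained in $A'\beta_A$ on each chart. It does not depend on $n$.

We claim that all sections of the powers of $\N\otimes\omega^{\boxtimes n}$ on $X^n$ are good. Suppose that the center of $v'$ lies over $\Spec A'$. \'Etale locally near the center, the $i$-th factor $\omega$ has a generator $\sigma_i$ equal to $du_i$ at a smooth point of the fiber, and to $du_i/u_i$ at a node, with $u_i$ regular. A wedge product of regular and logarithmic $1$-forms has at most a simple pole along $v'$. A pole can occur only if the center lies over a singular curve, and then $v'(a)\ge1$. Hence
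\[ a\,dt_1\wedge\dots\wedge dt_{3g-3}\wedge\sigma_1\wedge\dots\wedge\sigma_n \]
is regular at $v'$. On the other hand, the pull-back of $\eta_v$ vanishes at $v'$ to the order of the different. The different divides $h'(\theta)$, since $\theta$ is integral at $v$ and generates $F'/F$. This proves the claim.

Now choose an ample bundle $\mathcal L$ on $B$ with $\mathcal L\otimes\N$ ample. For all large $n$, the $\mathbb Q$-divisor $\omega-\frac1nf^*\mathcal L$ is big. So for suitable $m$, the sections of its $m$-th multiple embed an open subset of $X$. Products of $n$ such sections, one from each factor, multiplied by a nonzero section of $(\mathcal L\otimes\N)^{m}$, are good forms which embed an open subset of $X^n$. The ring of good forms therefore has transcendence degree $\dim M_{g,n}+1$.

This ring is stable under the Galois group of $F'/F$, and so is integral over its ring of invariants. The invariants are regular pluricanonical forms on $M_{g,n}$. This proves part (iii).

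\begin{thebibliography}{CHM}

\bibitem[CHM]{CHM} L. Caporaso, J. Harris, B. Mazur. {\em Uniformity of rational points.} J. Amer. Math. Soc. 10 (1997), 1--35.

\bibitem[CE]{CE} G. Casnati, T. Ekedahl. {\em Covers of algebraic varieties I.} J. Algebraic Geom. 5 (1996), 439--460.

\bibitem[CF]{CF} G. Casnati, C. Fontanari. {\em On the rationality of moduli spaces of pointed curves.} J. London Math. Soc. 75 (2007), 582--596.

\bibitem[CL]{CL} G. Chenevier, J. Lannes. {\em Automorphic forms and even unimodular lattices.} Springer, 2019.

\bibitem[CUV]{CUV} R. Concei\c{c}\~ao, D. Ulmer, J. F. Voloch. {\em Unboundedness of the number of rational points on curves over function fields.} New York J. Math. 18 (2012), 291--293.

\bibitem[dJ]{dJ} A. J. de Jong. {\em Smoothness, semi-stability and alterations.} Publ. Math. IH\'ES 83 (1996), 51--93.

\bibitem[dP]{dP} R. de Preter. {\em The Kodaira classification of the moduli space of pointed curves in genus $3$.} arXiv:2506.23812.

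\bibitem[FG]{FG} C. Faber, G. van der Geer. {\em Sur la cohomologie des syst\`emes locaux sur les espaces des modules des courbes de genre $2$ et des surfaces ab\'eliennes.} arXiv:math/0305094.

\bibitem[FC]{FC} G. Faltings, C.-L. Chai. {\em Degeneration of abelian varieties.} Springer, 1990.

\bibitem[K]{K} S. Keel. {\em Basepoint freeness for nef and big line bundles in positive characteristic.} Ann. of Math. 149 (1999), 253--286.

\bibitem[LVW]{LVW} A. Landesman, R. Vakil, M. M. Wood. {\em Low degree Hurwitz stacks in the Grothendieck ring.} arXiv:2203.01840.

\bibitem[L]{L} A. Logan. {\em The Kodaira dimension of moduli spaces of curves with marked points.} Amer. J. Math. 125 (2003), 105--138.

\bibitem[Pe]{Pe} D. Petersen. {\em Cohomology of local systems on the moduli of principally polarized abelian surfaces.} Pacific J. Math. 275 (2015), 39--61.

\bibitem[Po]{Po} B. Poonen. {\em Varieties without extra automorphisms I, II.} Math. Res. Lett. 7 (2000), 67--76, 77--82.

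\bibitem[PU]{PU} R. Pries, D. Ulmer. {\em Arithmetic of abelian varieties in Artin--Schreier extensions.} arXiv:1305.5247.

\bibitem[Sa]{Sa} W. Sawin. {\em $\overline M_{1,n}$ is usually not uniruled in characteristic $p$.} \'Epijournal G\'eom. Alg\'ebrique 3 (2019), Article 3.

\bibitem[Se]{Se} J.-P. Serre. {\em Formes modulaires et fonctions z\^eta $p$-adiques.} Lecture Notes in Math. 350, Springer, 1973, 191--268.

\bibitem[Sh]{Sh} T. Shioda. {\em An example of unirational surfaces in characteristic $p$.} Math. Ann. 211 (1974), 233--236.

\bibitem[W]{W} R. Weissauer. {\em Four dimensional symplectic Galois representations.} Ast\'erisque 302 (2005), 67--150.

\end{thebibliography}

\end{document}
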